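# Finite-time blow-up for pure-gravity water waves of small slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study irrotational, doubly periodic gravity water waves in three dimensions and infinite depth, without forcing or surface tension. We prove that a cascade to high frequencies can be completed in finite time. There are classical solutions, of class $H^s$ for any given $s<17/4$, whose curvature blows up at one point while the free surface remains a graph of arbitrarily small slope. If the period is large, the initial data can be arbitrarily small in $C^3$.

The proof uses infinitely many generations of weakly nonlinear waves. Each generation produces a cubic resonant drift that contracts the surface toward a point. The contraction shortens and steepens the next generation, which then acts on a much faster time scale.

## 1. Introduction

Water waves move energy between spatial scales, and a basic question is how far this transfer can go. Langella, Maspero, Murgante and Terracina [LMMT] recently constructed two-dimensional gravity waves with constant vorticity whose high Sobolev norms grow by an arbitrarily large finite factor. They ask whether such a cascade can end in a finite-time singularity (comment 7 after their Theorem 1.2). This belongs to an older problem, see [CW, LP]: can a regular free surface lose its regularity locally, without touching itself?

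We show that this happens for irrotational gravity waves in three dimensions, at arbitrarily small slope.

The fluid occupies the region $\{x_3<\eta(t,x)\}$, with $x\in\mathbb R^2$, and gravity equals $1$. Let $\phi$ be the harmonic velocity potential, $\psi$ its trace on the surface, and $G(\eta)$ the Dirichlet–Neumann operator. The vertical and horizontal velocities at the surface are
$$
B(\eta,\psi)=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V(\eta,\psi)=\nabla\psi-B(\eta,\psi)\nabla\eta .
$$
The equations of motion are
$$
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi=-\eta-\mathcal K(\eta,\psi),\qquad \mathcal K=\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2. \tag{1.1}
$$
A simple form of our result is the following.

**Theorem 1.1.** *For every $\delta>0$ there exist a period $\mathsf L$, a time $T<\infty$ and a solution $(\eta,\psi)\in C([0,T);H^4\times H^4)$ of (1.1) on $(\mathbb R/\mathsf L\mathbb Z)^2$ such that*
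$$
\|(\eta,\psi)(0)\|_{C^3}\le\delta,\qquad \sup_{t<T}\|(\eta,\psi)(t)\|_{C^1}\le\delta,\qquad \lim_{t\to T}\|\nabla^2\eta(t)\|_{L^2}=\infty .
$$

The known singularities are of other types. In the splash and splat singularities of [CCFGG, CS] the surface overturns and touches itself while staying smooth. In [CEG] the surface has a corner from the start. The self-similar corners of [C+] are driven by surface tension. To our knowledge, Theorem 1.1 is the first blow-up result for (1.1) in which an initially regular surface remains a graph of small slope.

### 1.1. Main theorem

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. A function is *symmetric* if it is invariant under $x_1\mapsto-x_1$ and $x_1\leftrightarrow x_2$. For maps and vector fields the word means equivariant.

**Theorem 1.2.** *Let $4<s<17/4$ and $\delta>0$. Let $(\eta_0,\psi_0)$ be any smooth symmetric solution of (1.1) on $[0,1]\times\mathbb T^2$, for instance the rest state. There is a solution $(\eta,\psi)\in C([0,1);H^s\times H^s)$ such that:*

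1. *$\|(\eta,\psi)-(\eta_0,\psi_0)\|_{C^1}+\|(V,B)-(V_0,B_0)\|_{L^\infty}\le\delta$ for all $t<1$;*
2. *$(\eta,\psi)$ stays bounded in $H^s$ outside every neighborhood of $x=0$;*
3. *$\|\nabla^2\eta(t)\|_{L^2}\to\infty$ as $t\to1$.*

We add some comments.

**1. Regularity.** System (1.1) is locally well posed for $(\eta,\psi)\in H^{r+1/2}$ and $(V,B)\in H^r$ with $r>2$ [ABZ]. Our solutions lie in this class with $r=3$, so they are the unique solutions with their data. We do not obtain $C^\infty$ data. The origin of the exponent $17/4$ is explained in Section 1.2.

**2. Smallness.** On $\mathbb R^2$, small localized data give global solutions [GMS, Wu2]. So do data that are small in a critical $L^2$-based Besov space [IPT]. Theorem 1.1 shows that for periodic waves pointwise smallness does not prevent blow-up. Our data are not small in $H^s$ on a fixed torus. That case remains open, as does the two-dimensional case considered in [LMMT].

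**3. The resonant drift.** From [LMMT] we take the idea that waves with resonant frequencies generate a steady, space-dependent transport field, which drives high modes to higher ones. Without vorticity the quadratic drift does not compress the surface, a fact known in the physics literature (see [DFL]). We use a cubic resonance instead.

**4. Cascades for the Euler equations.** Blow-up through infinitely many layers, each amplified by the earlier ones and analyzed backward in time, was developed by Córdoba, Martínez-Zoroa and Zheng [CM, CMZ]. Related constructions have produced singularities from smooth data, see [ABC, Z2]. Those layers carry vorticity. Ours are irrotational and disperse, and their strain oscillates with a mean far smaller than its amplitude.

### 1.2. Scheme of the proof and structure of the paper

We reverse time and construct a solution that is singular at $t=0$ and regular for $t>0$. Given an approximate solution of frequency $\Lambda$, we add a wave of frequency $\lambda=\Lambda^A$ and steepness $\epsilon=\lambda^{-\beta}$. Section 2 states this step precisely.

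**1. The drift (Section 3).** Standing waves with time frequencies $\omega$ and $2\omega$ create a mean surface flow of order $\epsilon^3$. A superposition of such pairs stretches the surface isotropically near the origin and hardly compresses it anywhere.

**2. Regularization (Section 4).** The new wave disperses over a distance $\lambda^{-1/2}$. The previous wave stretches this region by a factor close to $\lambda^{1/2}$, which lowers the frequency to about $\lambda^{1/2}$. The $H^{-1/4}$ norm of the elevation stays close to $\lambda^{-9/4}$. Hence the wave becomes small in $H^s$ for $s<17/4$.

**3. Normal form (Section 5).** The new wave must last more than $\epsilon^{-3}$ periods. It converges on the origin and then leaves, so its space-time $L^4$ norm is small, although its critical Sobolev norm is large. As in [Z1, IPT], we combine a normal form with Strichartz estimates. This gives an expansion to any order.

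**4. Effective equation (Section 6).** We average the motion of the surface particles, in the spirit of [AMc], and show that the new wave stretches the surface in its turn. Section 7 passes to the limit.

## 2. Basic properties of the water waves and functional setting

System (1.1) is invariant under $(\eta,\psi)(t)\mapsto(\eta,-\psi)(1-t)$. From now on time is reversed, and $b_0$ denotes the reversed reference solution.

**Parameters.** We choose, in this order: a small $\beta$ with $5\beta\le17/4-s$; a large $A$; the wave of Lemma 3.2; a small $\delta$; a large $\Lambda$. We set
$$
\lambda=\Lambda^A,\qquad \epsilon=\lambda^{-\beta},\qquad R=A\epsilon^{-3}\log\lambda .
$$

**Notation.** The constants in $\lesssim$ may depend on $s$, $b_0$, the parameters chosen before $\Lambda$, and the order of the estimate. We write $X\lessapprox Y$ if $X\lesssim\Lambda^CY$, where $C$ is *numerical*, that is, independent of $\beta$ and $A$. In an estimate with $m$ factors or derivatives, $C$ is replaced by $Cm$.

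Thus $\log\lambda\lessapprox1$. The choice of $A$ makes $\Lambda^C$ a small power of $\epsilon^{-1}$, and the choice of $\beta$ makes $R^C$ a small power of $\lambda$.

A function is *negligible* if each of its $C^k$ norms is $O(\Lambda^{-N})$ for every $N$. We omit negligible terms from estimates. A function has *frequency* $\lessapprox\mu$ if its part above frequency $\Lambda^C\mu$ is negligible. We write $\Pi_k$ for the Littlewood–Paley projections, $k\ge1$ dyadic.

### 2.1. Approximate solutions

We use two classical facts on the Dirichlet–Neumann operator, see [La, AM].

**(DN)** Suppose $\nabla\eta$ is bounded with all its derivatives. Then $G(\eta)$ is a classical pseudodifferential operator plus an operator bounded from $H^{-N}$ to $H^N$ for all $N$. The terms of its symbol are smooth functions of the derivatives of $\eta$, and the principal one is
$$
\ell=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}.
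$$
The bounds, which come from the factorization of the Laplacian, do not depend on the period.

The second fact is the shape derivative formula
$$
dG(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\operatorname{div}(V\zeta). \tag{2.1}
$$

Let $b=(\eta,\psi)$ be any smooth pair on $[0,1]\times\mathbb T^2$. Put $G=G(\eta)$, $D_t=\partial_t+V\cdot\nabla$ and
$$
P=-\partial_t\phi-\tfrac12|\nabla_{x,x_3}\phi|^2-x_3,\qquad \operatorname{Res}(b)=\big(\partial_t\eta-G\psi,\,-P|_{x_3=\eta}\big).
$$
The pair $b$ solves (1.1) exactly when $\operatorname{Res}(b)=0$. The Taylor coefficient is
$$
a=-\partial_3P|_{x_3=\eta}=1+D_tB-(\partial_3^2\phi)\operatorname{Res}_1(b). \tag{2.2}
$$
It is positive for $b_0$ by [Wu1].

The linearized operator, written in Alinhac's good unknown, is
$$
L_b(\zeta,\varphi)=\big(\partial_t\zeta+\operatorname{div}(V\zeta)-G\varphi,\ D_t\varphi+a\zeta\big).
$$
Let $S_b(t)$ be its propagator from time $0$ on $\mathcal H=H^{-1/4}\times H^{1/4}$. It preserves the symplectic form $\int\zeta\varphi'-\varphi\zeta'$. Hence $\|S_b(t)^{-1}\|=\|S_b(t)\|$.

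Extend $\phi$ smoothly and symmetrically above the surface. For $w=(\zeta,\varphi)$ define
$$
b\oplus w=\big(\eta+\zeta,\ \phi|_{x_3=\eta+\zeta}+\varphi\big),\qquad \mathcal G_w(f_1,f_2)=\big(f_1,\ f_2-B(\eta+\zeta,\varphi)f_1\big),
$$
$$
\mathcal F(w)=\begin{pmatrix}\operatorname{Res}_1(b)+\partial_t\zeta+\operatorname{div}\int_\eta^{\eta+\zeta}\nabla_x\phi\,dx_3-G(\eta+\zeta)\varphi\\[2pt] \partial_t\varphi+(\nabla_x\phi\cdot\nabla\varphi-P)|_{x_3=\eta+\zeta}+\mathcal K(\eta+\zeta,\varphi)\end{pmatrix}.
$$
If the extension were harmonic, the potential of $b\oplus w$ would be $\phi$ plus the harmonic extension of $\varphi$. Substitution would then give
$$
\operatorname{Res}(b\oplus w)=\mathcal G_w\mathcal F(w). \tag{2.3}
$$
In our setting $\Delta\phi$ vanishes to infinite order on the surface, $\phi$ varies on a scale $\Lambda^{-C}$, and $|\zeta|\lessapprox\lambda^{-1}$. Therefore (2.3) and its differential in $w$ hold up to negligible errors. The differential reads
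$$
L_{b\oplus w}\,\mathcal G_w=\mathcal G_w\,d\mathcal F(w)+\text{terms containing }\mathcal F(w)\text{ as a factor}. \tag{2.4}
$$
We write the Taylor series of $\mathcal F$ as
$$
\mathcal F(w)\sim\operatorname{Res}(b)+L_bw-\sum_{m\ge2}N_m(w,\dots,w). \tag{2.5}
$$

### 2.2. Reduction of the linearized operator

The next lemma expresses the conservation of wave action at high frequencies. The method is classical, see [Ta, GW].

**Lemma 2.1.** *Let $\Theta\ge1$. Assume that $a\gtrsim1$ and, for all $j,k\ge0$,*
$$
\big|D_t^j\nabla^k(\nabla\eta,\ a,\ \Theta^{-1/2}\nabla V)\big|\lesssim\Theta^{k+j/2}. \tag{2.6}
$$
*Put $\gamma=\sqrt{a\ell}$ and $\mathcal D=D_t+\frac12\operatorname{div}V$. There are real-linear pseudodifferential operators $\mathcal T$, $\mathcal Z$ and a symmetric operator $H$ such that, modulo smoothing operators,*
$$
\mathcal T\mathcal Z=I,\quad \mathcal Z\mathcal T=I,\quad L_b\mathcal T=\mathcal T(\mathcal D+iH),\quad \mathcal ZL_b=(\mathcal D+iH)\mathcal Z .
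$$
*At principal order $\mathcal Zw=(\gamma/a)^{1/2}\varphi-i(a/\gamma)^{1/2}\zeta$, and $H-\operatorname{Op}(\gamma)$ has order $-1/2$. All bounds are uniform in the variables $(\Theta^{1/2}t,\Theta x)$, with unknown $(\zeta,\Theta^{1/2}\varphi)$.*

*Proof.* Rescale to $\Theta=1$. By (2.6), commutation with $\mathcal D$ preserves the order of every operator below, as one sees in Lagrangian coordinates on unit time intervals. By (DN) we may replace $G$ by a real symmetric pseudodifferential operator.

Let $d=\operatorname{div}V$. We look for complex solutions with $\zeta=\mathsf K\varphi$. This requires $\mathcal D\varphi=(d/2-a\mathsf K)\varphi$ and
$$
[\mathcal D,\mathsf K]+\tfrac12(d\mathsf K+\mathsf Kd)-\mathsf Ka\mathsf K=G .
$$
Take $i\gamma/a$ as principal symbol of $\mathsf K$. The terms of orders $0,-\frac12,-1,\dots$ are found successively by dividing by $2i\gamma$. The term of order $0$ is real.

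Choose $\mathsf E$, with principal symbol $(a/\gamma)^{1/2}$, such that $\mathsf E^*\frac{\mathsf K-\mathsf K^*}{2i}\mathsf E=I$ modulo smoothing operators. The map $z\mapsto(\mathsf{KE}z,\mathsf Ez)$ intertwines $L_b$ with an operator $\mathcal D+iH$. It pulls the conserved form $\operatorname{Im}\int\zeta\bar\varphi$ back to $\|z\|_{L^2}^2$. So $H-H^*$ is smoothing, and we replace $H$ by its symmetric part.

The symbol of order $0$ of $iH$ is real by construction and imaginary by symmetry, so it vanishes. Finally, $\mathcal Tz=\operatorname{Re}(\mathsf{KE}z,\mathsf Ez)$ is elliptic, and we let $\mathcal Z$ be its parametrix. ∎

### 2.3. The iterative step

Fix standard symmetric smoothing operators $\mathcal J_\mu$ on $[0,1]\times\mathbb T^2$, satisfying
$$
\|\mathcal J_\mu f\|_{C^k}\lesssim\mu^k\|f\|_{C^0},\qquad \|f-\mathcal J_\mu f\|_{C^j}\lesssim\mu^{j-k}\|f\|_{C^k}\quad(j\le k).
$$
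Choose constants $C_k\ge\|b_0\|_{C^k}$ such that $\|\mathcal J_\mu f\|_{C^k}\le C_k\mu^k$ whenever $\|f\|_{C^0}\le\|b_0\|_{C^0}+1$.

We consider symmetric pairs $(b,\Xi)$, where $\Xi(t)$ is a diffeomorphism of $\mathbb T^2$. The *distance* between two pairs is
$$
\sup_t\big(\|b-b'\|_{C^1}+\|(V,B,a)-(V',B',a')\|_{L^\infty}+\|\Xi-\Xi'\|_{C^1}\big).
$$

**Definition 2.2.** The pair $(b,\Xi)$ is *$\Lambda$-admissible* if the following hold.

**(A1)** Its distance from $(b_0,\mathrm{id})$ is at most $\delta$, and $\|(b,\Xi-\mathrm{id})\|_{C^k_{t,x}}\le C_k\Lambda^{2k}$ for all $k$.

**(A2)** $\sup_t\|\operatorname{Res}(b)\|_{H^1}\le\Lambda^{-10A}$.

**(A3)** $\sup_t\|S_b(t)\|_{\mathcal H\to\mathcal H}\le\Lambda^2$.

**(A4)** The velocity $U$ in the coordinate $y=\Xi(t,x)$, defined by $D_t\Xi=U\circ\Xi$, has the form
$$
U=\sigma(t)q(y)y+E,\qquad \sigma\ge0,\quad \int_0^1\sigma\le A\log\Lambda,\quad \int_0^1\|\nabla E\|_{L^\infty}\le10\log\Lambda .
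$$
Here $q\in C_c^\infty(\{|y|<1\})$, $0\le q\le1$, $q=1$ for $|y|\le\Lambda^{-2}$, and $|y||\nabla q|\le1/A$.

The pair is *active* if moreover $\int_0^{\Lambda^{-1/4}}\sigma\ge\frac A2\log\Lambda$.

**Proposition 2.3.** *Let $(b,\Xi)$ be $\Lambda$-admissible, at distance at most $\delta/2$ from $(b_0,\mathrm{id})$. There is an active $\lambda$-admissible pair $(b',\Xi')$ such that:*

*(a) its distance from $(b,\Xi)$ is at most $\epsilon^{1/5}$;*

*(b) if $(b,\Xi)$ is active, then $\|b'-b\|_{H^s}\le\epsilon$ for $t\ge\Lambda^{-1/4}$;*

*(c) $\sup_t\|\vartheta(b'-b)\|_{H^s}\le C_\vartheta\epsilon$ for each smooth $\vartheta$ vanishing near $0$;*

*(d) $\|\Pi_k(\eta'-\eta)(0)\|_{H^2}\gtrsim\epsilon^{-1/2}$ for some $k\sim\lambda$.*

Sections 3–6 prove this proposition.

## 3. Analysis of resonances

Let $k_1,k_2,k_3\in\mathbb R^2\setminus\{0\}$, and let $\omega_j\in\mathbb R$ satisfy
$$
\omega_j^2=|k_j|,\qquad \omega_1+\omega_2+\omega_3=0,\qquad K:=k_1+k_2+k_3\ne0 .
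$$
Consider the formal solution of (1.1) whose linear elevation is $\sum\alpha_j|k_j|e^{i(k_j\cdot x-\omega_jt)}$, and whose higher terms are the forced plane waves. We work modulo $\alpha_j^2$. At order $\alpha_1\alpha_2\alpha_3$ the surface particles acquire a steady horizontal velocity $\alpha_1\alpha_2\alpha_3\,\mathsf u\,e^{iK\cdot x}$.

Put $\Sigma=|k_1|+|k_2|+|k_3|$ and, cyclically,
$$
c_3=|k_1||k_2|-k_1\cdot k_2,\qquad m_3=|k_1+k_2|+|k_3| .
$$

**Lemma 3.1.** *For fixed $\omega_j$, the vector $\mathsf u$ is a bounded function of the directions of the $k_j$. Moreover $K\cdot\mathsf u=\omega_1\omega_2\omega_3\,\Gamma$, where*
$$
\Gamma=2(\Sigma-|K|)(c_1c_2+c_2c_3+c_3c_1)-\sum_{j=1}^3c_j(m_j^2-|K|^2)(m_j-|K|). \tag{3.1}
$$

*Proof.* Let $Y=p+h(t,p)$ be the position of the particle with label $p$ in the lower half-space, and let $\tilde\phi=\phi\circ Y$. Then $\det\nabla Y$ is constant in time and $(\nabla Y)^T\dot Y=\nabla\tilde\phi$. On $p_3=0$ one has $\partial_t\tilde\phi=\frac12\dot Y\cdot\dot Y-Y_3$.

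Put $\kappa_j=(ik_j,|k_j|)$ and $\kappa_{12}=(i(k_1+k_2),|k_1+k_2|)$, so that $\kappa_1\cdot\kappa_2=c_3$. Put also $\mathsf e_j=\alpha_je^{\kappa_j\cdot p-i\omega_jt}$ and $\mathsf e_{12}=\alpha_1\alpha_2e^{\kappa_{12}\cdot p+i\omega_3t}$. The first-order terms are $h_j=\kappa_j\mathsf e_j$. At second order the three equations are solved by
$$
h_{12}=c_3\frac{\omega_1\kappa_1+\omega_2\kappa_2}{\omega_1+\omega_2}\,\mathsf e_1\mathsf e_2+\varpi\kappa_{12}\mathsf e_{12},\qquad \varpi=\frac{2c_3\omega_1\omega_2}{|k_1+k_2|-|k_3|},
$$
with $\tilde\phi_{12}=i\omega_3(c_3\mathsf e_1\mathsf e_2+\varpi\mathsf e_{12})$. The denominator does not vanish, by the strict subadditivity of the square root.

The steady third-order velocity $\bar u$ is divergence free, decays with depth, and is tangent to $p_3=0$. Let $v$ be the vector coefficient of one of the two terms of $h_{12}$. Modulo gradients, this term contributes
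$$
-2i\omega_3(\kappa_3\cdot v)\,\kappa_3\,e^{iK\cdot x+mp_3}
$$
to $\bar u$. Here $m=\Sigma$ for the first term and $m=m_3$ for the second.

Consider the divergence-free tangent field that equals $\kappa_3e^{iK\cdot x+mp_3}$ modulo gradients. Its vertical component has Laplacian $(mK\cdot k_3-|K|^2|k_3|)e^{iK\cdot x+mp_3}$. Its vertical derivative at $p_3=0$ is therefore $Fe^{iK\cdot x}$, with
$$
F=\frac{mK\cdot k_3-|K|^2|k_3|}{m+|K|}.
$$
Hence $K\cdot\mathsf u=\sum2\omega_3(\kappa_3\cdot v)F$, summed over both terms and over cyclic permutations. Since $F=O(|K|)$, the vector $\mathsf u$ is bounded.

For the second term of $h_{12}$,
$$
\kappa_3\cdot\kappa_{12}=\tfrac12(m_3^2-|K|^2),\qquad F=\tfrac12(|k_3|-|k_1+k_2|)(m_3-|K|).
$$
This gives the last sum in (3.1).

For the first term, let $c=c_1+c_2+c_3=\frac12(\Sigma^2-|K|^2)$. The numerator of $F$ is $2c\omega_3^2-\Sigma(c_1+c_2)$, and
$$
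\sum_{\rm cyc}c_3(\omega_1c_2+\omega_2c_1)\big(2c\omega_3^2-\Sigma(c_1+c_2)\big)=c\sum_{\rm cyc}\omega_1c_2c_3(\Sigma-2\omega_1^2).
$$
Since $\Sigma-2\omega_1^2=-2\omega_2\omega_3$, we obtain the first term of (3.1). ∎

To a solution $Z(\tau,X)$ of $\partial_\tau Z+i|D|^{1/2}Z=0$ on $\mathbb R^2$ we associate the real linear wave
$$
(\zeta_Z,\varphi_Z)=(\operatorname{Re}i|D|^{1/4}Z,\ \operatorname{Re}|D|^{-1/4}Z).
$$
We use finite sums
$$
W=\sum_je^{-i\omega_j\tau}f_j(X),\qquad f_j(X)=\mathsf c_jf(\omega_j^2X),\qquad f(X)=\int_{S^1}e^{i\mathsf n\cdot X}\mu(\mathsf n)\,d\mathsf n . \tag{3.2}
$$
Here the $\omega_j>0$ are distinct, $\mathsf c_j\in\mathbb C$, and $\mu\ge0$ is smooth and symmetric. Each term is a standing wave, because $f$ is real.

The *drift* $\bar U$ of $W$ is obtained by integrating $\mathsf ue^{iK\cdot X}$ over all resonant triples of plane waves in $W$. It is smooth, bounded and symmetric. By the Riemann–Lebesgue lemma, $\nabla\bar U\to0$ at infinity.

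**Lemma 3.2.** *There is a wave (3.2), with $\zeta_W(0,\cdot)\neq0$, whose drift satisfies*
$$
\|\nabla(\bar U-q_0(X)X)\|_{L^\infty}\le1/A .
$$
*Here $q_0\in C_c^\infty$ is radial, $0\le q_0\le1$, $q_0=1$ near $0$, and $|X||\nabla q_0|\le1/A$.*

*Proof.* First take the elevation $f(X)\cos\tau+f(4X)\sin2\tau$, with drift $\bar U_0$. Its resonant triples have frequencies $\pm(1,1,-2)$, and $\alpha_1\alpha_2\alpha_3$ is imaginary. By Lemma 3.1, $\operatorname{div}\bar U_0(0)$ is a nonzero multiple of the average of $\Gamma$ over the three directions.

Let $\mu$ concentrate at $\pm e_1,\pm e_2$. Up to symmetry $k_3=4e_1$, and the limiting configurations are the following.

| $(k_1,k_2)$ | $(c_1,c_2,c_3)$ | $K\cdot K$ | $\Gamma$ |
|---|---|---|---|
| $(e_1,e_1)$ | $(0,0,0)$ | 36 | 0 |
| $(e_1,-e_1)$ | $(8,0,2)$ | 16 | 64 |
| $(-e_1,-e_1)$ | $(8,8,0)$ | 4 | 128 |
| $(e_2,e_2)$ | $(4,4,0)$ | 20 | $>16$ |
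| $(e_2,-e_2)$ | $(4,4,2)$ | 16 | $>35$ |
| $(e_1,e_2)$ | $(4,0,1)$ | 26 | $>6$ |
| $(-e_1,e_2)$ | $(4,8,1)$ | 10 | $>38$ |

By continuity the average is positive for some smooth $\mu$. By symmetry $\nabla\bar U_0(0)$ is scalar. Multiplying the wave by a real constant, we get $\nabla\bar U_0(0)=I$.

Now add $N$ dilates of this wave, with ratios $M^j$ and suitable amplitudes. For large $M$ no resonant triple mixes different dilates. Thus
$$
\bar U=\frac1N\sum_{j=1}^NM^{-j}\bar U_0(M^jX).
$$
Let $q_0=\frac1N\sum_j\vartheta(M^jX)$, where $\vartheta$ is a radial bump function equal to $1$ near $0$. The functions $\nabla(\bar U_0-\vartheta X)$ and $|X||\nabla\vartheta|$ are continuous and vanish at $0$ and at infinity. So, for $M$ large, at each point at most one of their $N$ dilates exceeds $1/N$. Both quantities in the statement are therefore $O(1/N)$. ∎

## 4. Linear estimates

Let $(b,\Xi)$ be as in Proposition 2.3. Denote by $\Psi^m$ the operators whose symbols satisfy
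$$
|\partial_{t,x}^\alpha\partial_\xi^{\alpha'}p|\lessapprox\langle\xi\rangle^{m-|\alpha'|}.
$$
By (A1), (DN) and elliptic regularity, $G\in\Psi^1$, and its inverse on functions of zero mean lies in $\Psi^{-1}$. The traces of the derivatives of $\phi$ and $P$ are multipliers in $\Psi^0$. Lemma 2.1 applies with $\Theta=\Lambda^C$, and the operators it gives lie in these classes. On functions of frequency $\lessapprox\lambda$, operators in $\Psi^0$ have norm $\lessapprox1$ on every $L^p$.

### 4.1. Decrease of the frequency

Choose smooth functions $d_1,d_2,d_3$ on $\mathbb T^2$ such that $\sum d_i^2$ equals $|y|^2$ for $|y|\le1$ and vanishes only at $0$. Put
$$
\rho(t)=\min\Big\{\lambda^{-1/2}\exp\int_0^t\sigma,\ \Lambda^{-3}\Big\},\qquad \mathsf m^2=\rho^2+\sum d_i^2 .
$$
Where $q\ne1$ we have $\rho^2/\mathsf m^2\le\Lambda^{-2}$. Also $E(t,0)=0$ by symmetry. So (A4) gives
$$
(\partial_t+U\cdot\nabla)\log\mathsf m\le\sigma q+\tfrac12\varkappa,\qquad \tfrac12(\nabla U+\nabla U^T)\ge(\sigma q-\tfrac12\varkappa)I. \tag{4.1}
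$$
Here $\varkappa(t)=2\sigma/A+C\|\nabla E\|_{L^\infty}$ satisfies $\exp\int_0^1\varkappa\lessapprox1$.

Let $C_1$ be a large numerical constant and set
$$
\theta(t)=\Lambda^{C_1}\lambda^{1/2}\exp\int_0^t\varkappa,\qquad |f|_k=\theta^{-k}\|\mathsf m^k\nabla_y^kf\|_{L^2}.
$$
Let $\mathcal M$ be the class of families $f$, indexed by the admissible pairs, such that $\sup_t|f|_k\lesssim\lambda^c$ for all $k$, with $c$ independent of $k$. For $f\in\mathcal M$ and $\vartheta$ vanishing near $0$,
$$
f(t)\text{ has frequency }\lessapprox\lambda^{1/2}/\rho(t)\le\lambda,\qquad \vartheta f\text{ has frequency }\lessapprox\lambda^{1/2}. \tag{4.2}
$$

We also use a larger class $\mathcal M_0\supset\mathcal M$. It is defined in the same way with $\rho\equiv1$ and with $\Lambda^{C_2}\lambda$ in place of $\Lambda^{C_1}\lambda^{1/2}$, where $C_2$ is a sufficiently large numerical constant. Inequalities (4.1) still hold, and the elements of $\mathcal M_0$ have frequency $\lessapprox\lambda$.

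**Lemma 4.1.** *The classes $\mathcal M$ and $\mathcal M_0$ are algebras, stable under every $\Psi^m$. If $L_bw$ and $w(0)$ satisfy the bounds of one of these classes, so does $w$.*

*Proof.* The algebra property follows from the Leibniz rule and the Sobolev embedding.

Write $\mathsf m^{2k}=\sum p^2$, where $p$ runs over the products of $k$ factors taken from $\rho,d_1,d_2,d_3$. Commuting an operator with $\nabla$ preserves its order. Commuting it with $d_i$ gains one order, which absorbs one derivative. So, for $\mathsf A\in\Psi^m$, the commutator $[p\nabla^k,\mathsf A]$ is a sum of terms
$$
\mathsf A'p'\nabla^j,\qquad j<k, \tag{4.3}
$$
where $p'$ has $j$ factors and $\mathsf A'$ has order $m$ and size $\Lambda^{C(k-j)}$. This gives stability under $\Psi^m$.

By (A3), $w$ is polynomially bounded in $\mathcal H$, so the smoothing remainders of Lemma 2.1 belong to $\mathcal M$. It remains to treat $(\mathcal D+iH)z=F$, which we transfer unitarily to the coordinate $y$.

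Differentiate $|z|_k^2$. By (4.1), the top-order transport terms are compensated by the growth of $\theta$. Since $H$ is symmetric, all other terms have the form (4.3) with order at most $1/2$. Interpolation gives
$$
\|p'\nabla^jz\|_{H^{1/2}}\lesssim\theta^j(\theta/\rho)^{1/2}\big(|z|_j+|z|_{j+1}\big).
$$
Therefore
$$
\frac d{dt}|z|_k\lesssim\Lambda^C(\rho\theta)^{-1/2}\sum_{j\le k}|z|_j+|F|_k ,
$$
with $C$ independent of $k$. As $\rho\theta\ge\Lambda^{C_1}\ge\Lambda^{2C}$, Gronwall's lemma concludes the proof. ∎

### 4.2. Strichartz estimates

We normalize at the scale of the new wave:
$$
u=\lambda^{5/4}\big(\langle D\rangle^{-1/4}\zeta,\ \langle D\rangle^{1/4}\varphi\big),\qquad \mathsf D=\langle D\rangle/\lambda,\qquad \|f\|_{r,p}=\lambda^{\frac1{2r}+\frac2p}\|f\|_{L^r_tL^p_x}.
$$
Let $\mathbb L$ be the operator $\lambda^{-1/2}L_b$ written in the variable $u$, and put
$$
\|u\|_{\mathsf S}=\|u\|_{\infty,2}+\|\mathsf D^{-3/4}u\|_{2,\infty}.
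$$
At frequency $\lessapprox\lambda$, interpolation and Bernstein's inequality give
$$
\|\mathsf D^{-3/8}u\|_{4,4}+\|\mathsf D^{-1/3}u\|_{\infty,3}\lessapprox\|u\|_{\mathsf S}. \tag{4.4}
$$

**Lemma 4.2.** *If $\mathbb Lu=F_1+F_2$ and all three functions have frequency $\lessapprox\lambda$, then*
$$
\|u\|_{\mathsf S}\lessapprox\lambda\|u(0)\|_{L^2}+\|F_1\|_{1,2}+\|\mathsf D^{1/4}F_2\|_{4/3,4/3}.
$$

*Proof.* Let $L_bw=0$ and $\|w(0)\|_{\mathcal H}=1$. Put $z=\Pi_k\mathcal Zw$. By (A3) and Lemma 2.1, both $z$ and $(D_t+i\operatorname{Op}\gamma)z$ are $\lessapprox1$ in $L^\infty L^2$. We claim that $\|z\|_{L^2L^\infty}\lessapprox k^{3/4}$ for $k\lessapprox\lambda$. For $k\lessapprox1$ this is Bernstein's inequality.

For larger $k$, cut $[0,1]$ into $\Lambda^C$ intervals and use Lagrangian coordinates on each. Then $D_t=\partial_t$ and $\gamma=|\mathsf M(t,x)\xi|^{1/2}$. The matrices $\mathsf M^{\pm1}$ are bounded and vary in time by less than a small constant.

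Take a partition of unity at scale $k^{-1/2}$, and freeze $\mathsf M$ at the center of each piece. At frequency $k$, the commutator with the cutoff and the freezing error are both $\lessapprox1$ in $L^2$, square-summably over the pieces.

The Hessian of $|\xi|^{1/2}$ is nondegenerate. So each frozen propagator has a kernel bounded by $Ck^2(1+k^{1/2}|t-t'|)^{-1}$. The $TT^*$ argument and Schur's test bound it from $L^2$ to $L^2L^\infty$ by $Ck^{3/4}(\log k)^{1/2}$. Duhamel's formula and square summation prove the claim.

This treats $u(0)$ and, by (A3), also $F_1$. For $F_2$ we use the dual of the $L^4$ estimate, since $S_b^{-1}$ is the symplectic adjoint of $S_b$. We conclude by the Christ–Kiselev lemma [CK]: a bounded integral operator $L^p_t\to L^r_t$ with $p<r$ stays bounded when its kernel is restricted to $t'<t$. ∎

## 5. Normal form and construction of the new wave

### 5.1. Multilinear estimates

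We keep the name $N_m$ for $\lambda^{-1/2}N_m$ written in the variable $u$. By (2.1), each additional factor $\zeta$ in (2.5) comes with at most one additional operator $\nabla$ or $G$. The function $\varphi$ always appears under one of these operators, and so does the whole first component of $N_m$. Counting powers of $\lambda$, we find
$$
N_m(u_1,\dots,u_m)=\mathsf D^{1/4}\tilde N_m(\mathsf D^{1/4}u_1,\dots,\mathsf D^{1/4}u_m). \tag{5.1}
$$
Here $\tilde N_m$ is built from products and from operators $\mathsf A\mathsf D^\alpha$, with $\mathsf A\in\Psi^0$ and $\alpha\ge0$. The terms coming from $\phi$ and $P$ carry an extra factor $\lambda^{-1/2}$.

**Lemma 5.1 (Normal form).** *Let $k_0,k_1,k_2$ be dyadic, with $k=\min k_j\ge\Lambda^C$. Let $\mathcal L_j=D_t+i\iota_j\operatorname{Op}\gamma$, where $\iota_0=1$ and $\iota_1,\iota_2=\pm1$. There are bilinear operators $\mathfrak b,\mathfrak b'$ such that, for $z_j$ of frequency $\sim k_j$,*
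$$
\mathcal L_0\Pi_{k_0}\mathfrak b(z_1,z_2)=\Pi_{k_0}\big[z_1z_2+\mathfrak b(\mathcal L_1z_1,z_2)+\mathfrak b(z_1,\mathcal L_2z_2)\big]+\mathfrak b'(z_1,z_2).
$$
*Both satisfy Hölder's inequalities with constant $\lessapprox k^{-1/2}$.*

*Proof.* Let $\Phi=\gamma(\xi_1+\xi_2)-\iota_1\gamma(\xi_1)-\iota_2\gamma(\xi_2)$. Since $\gamma^2$ is a norm in $\xi$, we have $|\Phi|\gtrsim k^{1/2}$.

Among the three frequencies, take as variables the lowest one $\xi$ and another one $\xi'$, of size $k'$. Separating the cases in which the two high frequencies carry equal or opposite signs in $\Phi$, we get
$$
|\partial_{t,x}^\alpha\partial_\xi^{\alpha_1}\partial_{\xi'}^{\alpha_2}\Phi^{-1}|\lessapprox k^{-1/2-|\alpha_1|}k'^{-|\alpha_2|}.
$$
Define $\mathfrak b$ by duality through the trilinear form whose symbol is $1/(i\Phi)$, smoothly cut off to the given frequencies. This form equals
$$
\iiint\mathsf k(t,x,p,p')\,z(x-p)\,z'(x-p')\,z''(x)\,dp\,dp'\,dx ,
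$$
where $z$ is the factor of lowest frequency. The kernel decays rapidly outside $|p|\lesssim1/k$, $|p'|\lesssim1/k'$, and has mass $\lessapprox k^{-1/2}$. This gives the Hölder bounds.

Moving $D_t$ through the form produces the kernels $D_t\mathsf k$, $\mathsf k\operatorname{div}V$, $\operatorname{div}_p\big((V(x)-V(x-p))\mathsf k\big)$, and the analogue of the last one in $p'$. They all obey the same bounds as $\mathsf k$.

Applying $\operatorname{Op}\gamma$ to a factor multiplies the symbol by $\gamma$ evaluated at the frequency of that factor, up to an error of the same type. For $z''$ this frequency may be replaced by $-\xi-\xi'$, because the difference is integrated by parts in $x$. The three principal contributions add up to $i\Phi/(i\Phi)=1$.

Finally, $[\mathcal L_0,\Pi_{k_0}]$ is $\lessapprox1$ on $L^p$. ∎

Define
$$
[u]'=\|\mathsf D^{-1/4}\mathbb Lu\|_{2,2}+\lambda^{-1/4}\|u\|_{\infty,2},\qquad [u]=\|\mathsf D^{-1/4}u\|_{4,4}+\|\mathsf D^{-1/4}u\|_{\infty,3}+[u]' .
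$$
The quantity $[u]$ can be small even when $\|u\|_{\mathsf S}$ is large. We write $\mathbb L^{-1}$ for the solution operator with zero initial data.

**Lemma 5.2.** *Let $u_j\in\mathcal M_0$ and $u=\mathbb L^{-1}N_m(u_1,\dots,u_m)$. Then*
$$
\|u\|_{\mathsf S}+[u]\lessapprox[u_1]\cdots[u_m]. \tag{5.2}
$$
*For $m=2$, the normal form operator $\mathfrak B$ defined below satisfies*
$$
\|u-\mathfrak B(u_1,u_2)\|_{\mathsf S}\lessapprox\|\mathsf D^{-1/4}u_1\|_{\infty,3}\|\mathsf D^{-1/4}u_2\|_{\infty,3}+[u_1]'[u_2]+[u_1][u_2]'. \tag{5.3}
$$

*Proof.* By Bernstein's inequality, $\|u_j\|_{\infty,\infty}\lessapprox[u_j]$. Placing two factors of (5.1) in $L^4$ bounds $\|\mathsf D^{-1/4}N_m\|_{2,2}$. By (4.4) it remains to bound $\|u\|_{\mathsf S}$. For $m\ge3$ we place three factors in $L^4$ and apply Lemma 4.2.

Let $m=2$ and decompose $N_2$ into dyadic blocks. If all three frequencies exceed $\Lambda^C$, write the inputs as $\mathcal Tz$ and apply $\mathcal Z$ to the output. The block becomes a sum of terms $\mathsf A_0(z_1z_2)$, where each $z_j$ is a pseudodifferential operator applied to $z$ or $\bar z$. These operators commute with the $\mathcal L_j$ up to operators of the same order, so Lemma 5.1 applies.

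Sum the blocks and map back by $\mathcal T$. We obtain $\mathfrak B$ with
$$
\mathbb L\mathfrak B(u_1,u_2)=N_2(u_1,u_2)+\mathfrak B(\mathbb Lu_1,u_2)+\mathfrak B(u_1,\mathbb Lu_2)+\lambda^{-1/2}\mathfrak B'(u_1,u_2).
$$
The blocks with a frequency $\lessapprox1$ are simply included in $\mathfrak B'$.

Put $r_j=k_j/\lambda\lessapprox1$. Each block of $\mathfrak B$ and $\mathfrak B'$ has Hölder constant $\lessapprox(r_0r_1r_2)^{1/4}(\min r_j)^{-1/2}$. Hence $\mathsf D^{1/4}\mathfrak B(\mathsf D^{1/4}\cdot,\mathsf D^{1/4}\cdot)$ has Hölder constant $\lessapprox1$.

The two terms containing $\mathbb Lu_j$ are thus estimated in the last norm of Lemma 4.2, through $L^2\times L^4\to L^{4/3}$. The term $\mathfrak B'$ is estimated in the same way. There the input of higher frequency needs no weight, and we use $\lambda^{-1/2}\|u_j\|_{2,2}\le\lambda^{-1/4}\|u_j\|_{\infty,2}$.

Finally, Bernstein's inequality gives
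$$
\|\mathfrak B\|_{\infty,2}\lessapprox\|\mathsf D^{1/4}\mathfrak B\|_{\infty,3/2}\lessapprox\prod_j\|\mathsf D^{-1/4}u_j\|_{\infty,3},
$$
$$
\|\mathsf D^{-3/4}\mathfrak B\|_{2,\infty}\lessapprox\|\mathsf D^{1/4}\mathfrak B\|_{2,2}\lessapprox[u_1][u_2].
$$
The first bound also controls the initial value of $u-\mathfrak B$. This proves (5.3) and (5.2). ∎

### 5.2. The linear wave

Let $W$ be the wave of Lemma 3.2. Fix an even function $\chi(\tau)=\int\hat\chi(\nu)e^{-i\nu\tau}d\nu\ge0$, with $\hat\chi\in C_c^\infty$ and $\int_0^\infty\chi^3=1$. Define the free wave
$$
Z(\tau,X)=\sum_j\int\hat\chi(\nu)\,e^{-i(\omega_j+\nu/R)\tau}f_j\Big(\big(1+\tfrac{\nu}{R\omega_j}\big)^2X\Big)\,d\nu .
$$
Its Fourier transform in $X$ is smooth, has size $R$, and is supported in annuli of width $1/R$. Hence $\|Z\|_{L^2_X}\sim R^{1/2}$, and $Z$ is negligible for $|X|\ge\Lambda(R+|\tau|)$.

By stationary phase, $|f|+|\nabla f|\lesssim\langle X\rangle^{-1/2}$. So $|Z|\lesssim\langle X\rangle^{-1/2}$, and Plancherel's theorem in $\tau$ gives $\int|Z|^2d\tau\lesssim R\langle X\rangle^{-1}$. For $0\le\tau\lessapprox\lambda^{1/2}$ it follows that
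$$
\|Z\|_{L^4_{\tau,X}}\lessapprox R^{1/4},\qquad \|Z\|_{L^3_X}\le\|Z\|_{L^4_X}^{2/3}\|Z\|_{L^2_X}^{1/3}\lessapprox R^{1/6}. \tag{5.4}
$$

Subtract $f_j(X)$ inside the integral defining $Z$. The difference and its $\nu$-derivative are $O(\langle X\rangle^{1/2}/R)$. One integration by parts gives $|Z-\chi(\tau/R)W|\lesssim\langle X\rangle^{1/2}/(R+\tau)$. Therefore
$$
|Z-\chi(\tau/R)W|\lesssim\min\{\langle X\rangle^{-1/2},(R+\tau)^{-1/2}\}. \tag{5.5}
$$

Let $\mathsf g=a(0,0)$. Define $w_1$ by $L_bw_1=-\operatorname{Res}(b)$, with the periodization of
$$
\epsilon\big(\lambda^{-1}\zeta_Z,\ \mathsf g^{1/2}\lambda^{-3/2}\varphi_Z\big)(0,\lambda x) \tag{5.6}
$$
as initial datum. Then $w_1$ is symmetric, and $w_1\in\mathcal M$ by Lemma 4.1. Let $u_1$ be its normalized form.

**Lemma 5.3.** *One has*
$$
\|u_1\|_{\mathsf S}\lessapprox\epsilon^{-1/2},\quad \|\mathsf D^{-1/4}u_1\|_{\infty,3}\lessapprox\epsilon^{1/2},\quad [u_1]'\lessapprox\epsilon,\quad [u_1]\lessapprox\epsilon^{1/4}.
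$$
*On the time interval $\sqrt{\mathsf g\lambda}\,t\ge R^2$ one has $\|u_1\|_{2,\infty}\lessapprox\epsilon$.*

*Proof.* The first and third bounds follow from Lemma 4.2 and (A2).

Let $t_1$ be the first time at which $\rho=\lambda^{-2/5}$, or $t_1=1$ if there is none. After $t_1$ the frequency is $\lessapprox\lambda^{9/10}$, by (4.2). By (4.4), all the remaining norms on $[t_1,1]$ are then $\lessapprox\lambda^{-1/120}\epsilon^{-1/2}\le\epsilon$.

Consider now $[0,t_1]$. Symmetry implies $\nabla\eta(t,0)=0$, and it implies that $\gamma$ is even in $x$. It also gives $V=(\dot J/J)x+O(\Lambda^C|x|^3)$ for a scalar function $J(t)$ with $J(0)=1$. By (A4), $1\lessapprox J\lessapprox\lambda^{1/10}$. Put
$$
z^0=\epsilon\,\mathsf g^{1/4}\lambda^{-5/4}J^{-1}Z\big(\tau(t),\lambda x/J\big),\qquad \tau(t)=\int_0^t\sqrt{\lambda a(t',0)/J(t')}\,dt' .
$$
This function has frequency $|\xi|\sim\lambda/J$ and is concentrated in $|x|\lessapprox J\lambda^{-1/2}$. It solves $(\mathcal D+iH)z^0=0$ up to a relative $L^2$ error
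$$
\lessapprox|x|^3|\xi|+|x|^2|\xi|^{1/2}+|\xi|^{-1/2}\lessapprox\lambda^{-3/10}.
$$
Its initial value agrees with $\mathcal Zw_1(0)$ to the same accuracy. By Lemma 4.2,
$$
w_1-\mathcal Tz^0\ \text{ has normalized $\mathsf S$-norm }\lessapprox\lambda^{-3/10}\epsilon^{-1/2}\ \text{ on }[0,t_1]. \tag{5.7}
$$
For $\mathcal Tz^0$ the claimed bounds follow from (5.4) and (5.5), because the changes of variables produce only negative powers of $J$. ∎

### 5.3. The new approximate solution

For $m\ge2$ define recursively
$$
u_m=\mathbb L^{-1}\sum_{j\ge2}\ \sum_{m_1+\dots+m_j=m}N_j(u_{m_1},\dots,u_{m_j}).
$$
These functions lie in $\mathcal M$. By Lemmas 5.2 and 5.3,
$$
\|u_m\|_{\mathsf S}+[u_m]\lesssim(\Lambda^C\epsilon^{1/4})^m .
$$
Put $u=\sum_{m\le m_0}u_m$, with $m_0$ fixed below, and let $w=(\zeta,\varphi)$ be the corresponding perturbation. Then
$$
[u]\lessapprox\epsilon^{1/4},\qquad \|u-u_1\|_{\mathsf S}\lessapprox\epsilon^{1/2},\qquad \|u-u_1-\mathfrak B(u_1,u_1)\|_{\mathsf S}\lessapprox\epsilon^{3/4}. \tag{5.8}
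$$
The equations for the $u_m$ express $\lambda^{-1/2}D_tu_m$ through operators of the type appearing in (5.1). By induction,
$$
\|(\lambda^{-1/2}D_t)^j(\lambda^{-1}\nabla)^ku\|_{L^\infty}\lessapprox\epsilon^{1/4}. \tag{5.9}
$$
The derivatives of $\operatorname{Res}(b)$ that occur here are controlled by interpolation between (A1) and (A2).

Taylor remainders are estimated by (2.1) and (DN), applied to the surfaces $\eta+\varsigma\zeta$, $0\le\varsigma\le1$, rescaled by $\Lambda^C\lambda$. In any fixed norm, the remainder of order $m$ is at most a fixed power of $\lambda$ times $(\Lambda^C\epsilon^{1/4})^m$. We fix $m_0$, depending only on $\beta$ and $A$, so that $\|\mathcal F(w)\|_{C^2}\le\lambda^{-20A}$. We then set
$$
b'=\mathcal J_{\lambda^2}(b\oplus w).
$$
By (5.9) the smoothing makes a negligible change. So (2.3) gives **(A2)** for $b'$.

Expand $V'$, $B'$ and $a'$ in powers of $w$, using (2.2) for $a'$. Then (5.9) proves the parts of **(A1)** and **(a)** that concern $b'$. It also shows that $b'$ satisfies (2.6) with $\Theta=\Lambda^C\lambda$.

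Next, $\|w\|_{\mathcal H}\lessapprox\lambda^{-9/4}\epsilon^{-1/2}$. If $(b,\Xi)$ is active and $t\ge\Lambda^{-1/4}$, then $\rho=\Lambda^{-3}$. Hence (4.2) yields
$$
\|w(t)\|_{H^s}\lessapprox\lambda^{\frac12(s+\frac14)-\frac94}\epsilon^{-1/2}\le\epsilon^2 .
$$
The same bound holds for $\vartheta w$ at all times. With Moser's composition estimate, this proves **(b)** and **(c)**. Property **(d)** follows from (5.6), since $w(0)=w_1(0)$ and $\|\zeta_Z(0)\|_{L^2}\gtrsim R^{1/2}$.

**Lemma 5.4.** *Condition* **(A3)** *holds for $b'$.*

*Proof.* Let $(g,F)\in\mathcal H\times C([0,1];\mathcal H)$ have norm $1$. We construct, linearly in $(g,F)$, an approximate solution of $L_{b'}v=F$, $v(0)=g$. It will have norm $\lessapprox\lambda$ and an error of norm at most $1/2$. A Neumann series then gives $\|S_{b'}(t)\|\lessapprox\lambda$, which implies (A3).

Apply Lemma 2.1 to $b'$ with $\Theta=\Lambda^C\lambda$, and solve
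$$
(\mathcal D'+iH')z=\mathcal Z'F,\qquad z(0)=\mathcal Z'g.
$$
The propagator of this equation is unitary. Converting between $\mathcal H$ and the rescaled norms costs $\Theta^{1/2}$, so $\|\mathcal T'z\|_{\mathcal H}\lessapprox\lambda^{1/2}$. The errors $(g_1,F_1)$ left by $\mathcal T'z$ have norm $\lessapprox\lambda$. They come from operators that are smoothing at scale $\Theta$, so they lie in $\mathcal M_0$.

By (2.4), it remains to solve $d\mathcal F(w)v=\mathcal G_w^{-1}F_1$ with $v(0)=\mathcal G_w^{-1}g_1$. Since $|B(\eta+\zeta,\varphi)|\lessapprox\lambda^{-1/2}$, the maps $\mathcal G_w^{\pm1}$ have norm $\lessapprox1$ in $\mathcal H$ at frequency $\lessapprox\lambda$.

Let $v_0$ solve this problem with $L_b$ in place of $d\mathcal F(w)$. In normalized variables, put
$$
v_{j+1}=\mathbb L^{-1}\sum_{2\le m\le m_0}mN_m(u,\dots,u,v_j).
$$
All $v_j$ lie in $\mathcal M_0$. Lemma 4.2 bounds $\|v_0\|_{\mathsf S}+[v_0]$ by $\Lambda^C$ times the normalized size of $(g_1,F_1)$. By (5.2) and (5.8), each further step gains a factor $\Lambda^C\epsilon^{1/4}$. A long enough finite sum of the $v_j$ therefore has the required properties. ∎

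## 6. The effective equation

It remains to construct $\Xi'$ and to prove (A4). We transform the equation $\dot x=V'(t,x)$ of the surface particles. Call a vector field $E$ *small* if
$$
\int_0^1\big(\|\nabla E\|_{L^\infty}+\lambda\|E\|_{L^\infty}\big)\,dt\lessapprox\epsilon^{1/4}.
$$
If $F$ has frequency $\lessapprox\lambda$ and $\|F\|_{1,\infty}\lessapprox\epsilon^{1/4}$, then $\lambda^{-1/2}F$ is small. In particular, the following fields are small:

- $\mathsf A\zeta$ with $\mathsf A\in\Psi^0$, because $\lambda^{-1/2}\|u\|_{1,\infty}\le\lambda^{-1/4}\|u\|_{2,\infty}$;
- all terms of degree at least four in $u$, because $\|u\|_{4,\infty}^4\lessapprox[u]^4\lessapprox\epsilon$.

**Step 1: removal of the linear term.** Up to a negligible error,
$$
V'=\nabla_x\phi|_{x_3=\eta+\zeta}+V(\eta+\zeta,\varphi).
$$
Let $\mathcal R=V(\eta,\cdot)\,G^{-1}\in\Psi^0$ and $h_1=\mathcal R\zeta$. We have $V(\eta,\varphi)=\mathcal RG\varphi$, and the first component of $\mathcal F(w)$ expresses $G\varphi$ through $D_t\zeta$. So, with $v=V'-V$, the field $v-D_th_1$ is small up to terms at least quadratic in $w$.

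The variable $x'=x-h_1(t,x)$ satisfies
$$
\dot x'=(V+v-D_th_1-v\cdot\nabla h_1)(x).
$$
Since $\lambda|h_1|\lessapprox\epsilon^{1/4}$, we can expand around $x'$. The difference $V(x)-V(x')$ is small, and we find
$$
\dot x'=V+\lambda^{-1/2}\big(\mathcal Q(u,u)+\mathcal C(u,u,u)\big)+\text{small}. \tag{6.1}
$$
Here $\mathcal Q$ and $\mathcal C$ are symmetric multilinear expressions in $(\zeta,\nabla\varphi)$, built like $\tilde N_m$.

**Step 2: reduction to the linear wave.** Put
$$
\mathcal C_1(u_1)=\mathcal C(u_1,u_1,u_1)+2\mathcal Q(u_1,\mathfrak B(u_1,u_1)).
$$
By (5.8) and Lemma 5.3, the bracket in (6.1) can be replaced by $\mathcal Q(u_1,u_1)+\mathcal C_1(u_1)$. The largest error is
$$
\|u_1\|_{2,\infty}\,\|u-u_1-\mathfrak B(u_1,u_1)\|_{2,\infty}\lessapprox\epsilon^{-1/2}\epsilon^{3/4}=\epsilon^{1/4}.
$$
From now on let $\tau=\sqrt{\mathsf g\lambda}\,t$ and $X=\lambda x'$. By the last bound of Lemma 5.3, the times $\tau\ge R^2$ give a small contribution.

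**Step 3: freezing of the coefficients.** Let $\tau\le R^2$. Then $|J-1|\lessapprox\lambda^{-1/2}R^2$. By (5.7), $w_1$ agrees with the flat linear wave issued from (5.6), up to $O(\lambda^{-1/4})$ in the normalized $L^2$ norm.

Consider functions $F(X)$ of bounded frequency with $\|\langle X\rangle^{1/2}F\|_{L^2}\le R^C$. This class contains $Z$. It is preserved by products, derivatives and Riesz transforms, because $\langle X\rangle$ is an $A_2$ weight on $\mathbb R^2$.

Up to an $L^2$ error $\lambda^{-1/40}R^C$, such a function is concentrated in $|X|\le\lambda^{1/10}$ and at frequencies above $\lambda^{-1/20}$. There each operator in (6.1) agrees with its principal symbol at $(t,x)=(0,0)$, up to a numerical negative power of $\lambda$. The same holds for the blocks of $\mathfrak B$. Blocks with output frequency $r_0\le\lambda^{-1/20}$ contribute $O(r_0R^C)$ to $(\zeta,\nabla\varphi)$, by Bernstein's inequality.

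As $\beta$ is small, all these errors are small. We may therefore replace $\mathcal Q$ and $\mathcal C_1$ by the corresponding Fourier multipliers $\mathcal Q^0$ and $\mathcal C_1^0$ of the flat surface. We may also insert a radial cutoff $\vartheta_\lambda$ at $|X|\sim\lambda^{1/4}$. The nonlinear part of (6.1) becomes
$$
\sqrt{\mathsf g/\lambda}\;\vartheta_\lambda\big(\epsilon^2\mathcal Q^0(Z,Z)+\epsilon^3\mathcal C_1^0(Z)\big).
$$

**Step 4: reduction to standing waves.** The flat multilinear operators are bounded on $L^{24}$ for inputs of frequency $\sim1$. For the frozen $\mathfrak B$, the low output frequencies are summed by Bernstein's inequality from $L^{12}$ to $L^{24}$.

We have $W\in L^{24}$, and (5.5) gives $\|Z-\chi(\tau/R)W\|_{L^{24}}\lesssim(R+\tau)^{-5/12}$. Replacing $Z$ by $\chi(\tau/R)W$ thus costs
$$
\epsilon^2\int_0^{R^2}\Big(\chi(\tau/R)R^{-5/12}+(R+\tau)^{-5/6}\Big)d\tau\lesssim\epsilon^2R^{7/12}\lessapprox\epsilon^{1/4}.
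$$
Hence, on all of $[0,1]$,
$$
\dot x'=V+\sqrt{\mathsf g/\lambda}\;\vartheta_\lambda\big(\epsilon^2\chi^2\mathcal Q^0(W,W)+\epsilon^3\chi^3\mathcal C_1^0(W)\big)+\text{small}. \tag{6.2}
$$

**Step 5: averaging.** Both $\mathcal Q^0(W,W)$ and $\mathcal C_1^0(W)$ are trigonometric polynomials in $\tau$. Every term of $\mathcal Q^0$ contains one factor $\zeta$ and one factor $\varphi$. For a standing wave these are in quadrature, so $\mathcal Q^0(W,W)$ has zero mean.

The mean of $\mathcal C_1^0(W)$ is the drift $\bar U$ of Section 3. Indeed, the frozen $\mathfrak B$ gives the forced second-order waves. Step 1, applied to the formal solution of that section, then identifies this mean with the steady cubic velocity of the particles.

Denote by $\partial_\tau^{-1}$ the primitive with zero mean, and set
$$
h_2=\lambda^{-1}\vartheta_\lambda\Big(\epsilon^2\chi^2\,\partial_\tau^{-1}\mathcal Q^0(W,W)+\epsilon^3\chi^3\,\partial_\tau^{-1}\big(\mathcal C_1^0(W)-\bar U\big)\Big),\qquad x''=x'-h_2 .
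$$
This change of variable removes the oscillating terms of (6.2) and creates three errors. The derivative of $\chi$ contributes $\epsilon^2$, products contribute $\epsilon^4R$, and $V\cdot\nabla h_2$ contributes $\lessapprox\lambda^{-1/4}\epsilon^2R$, because $V(t,0)=0$. All three are small. Therefore
$$
\dot x''=V+\sigma'(t)\,\lambda^{-1}(\vartheta_\lambda\bar U)(\lambda x'')+\text{small},\qquad \sigma'=\epsilon^3\sqrt{\mathsf g\lambda}\,\chi^3(\tau/R). \tag{6.3}
$$
We have $\int_0^\infty\sigma'=\epsilon^3R=A\log\lambda$. All but a negligible part of this integral comes from $t\le\lambda^{-1/4}$.

**Step 6: conclusion.** Define $\Xi'$ by
$$
\Xi'-\mathrm{id}=\mathcal J_{\lambda^2}\big(\Xi\circ(\mathrm{id}-h_2)\circ(\mathrm{id}-h_1)-\mathrm{id}\big).
$$
The smoothing again makes a negligible change, and the remaining parts of (A1) and (a) follow.

The new velocity $U'$ is the push-forward of (6.3) by $\Xi$. The term $V$ becomes $U$, and (A4) for $(b,\Xi)$ gives
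$$
\int_0^1\|\nabla U\|_{L^\infty}\le(A+11)\log\Lambda\le2\log\lambda .
$$
Put $q'(y)=q_0(\lambda y)$ and $E'=U'-\sigma'q'(y)y$. The map $\Xi$ fixes the origin and is $\delta$-close to the identity in $C^1$. So Lemma 3.2 gives
$$
\int_0^1\|\nabla E'\|_{L^\infty}\le2\log\lambda+\Big(\frac2A+C(q_0)\delta\Big)A\log\lambda+1\le10\log\lambda ,
$$
by the choice of $\delta$. Thus **(A4)** holds and $(b',\Xi')$ is active. Proposition 2.3 is proved. ∎

## 7. Proof of the main theorems

**Proof of Theorem 1.2.** We may assume that $\delta$ is small. For large $\lambda_0$, the pair $(b_0,\mathrm{id})$ is $\lambda_0$-admissible with $\sigma=0$. Put $\lambda_{n+1}=\lambda_n^A$ and $\epsilon_n=\lambda_n^{-\beta}$. Take $\lambda_0$ so large that $\sum_{n\ge1}\epsilon_n^{1/5}\le\delta/2$. Proposition 2.3 then gives active $\lambda_n$-admissible pairs $(b_n,\Xi_n)$ for all $n\ge1$.

By (a), $b_n$ converges in $C([0,1];C^1)$ to a limit $b=(\eta,\psi)$. By (b), it also converges in $C([t_0,1];H^s\times H^s)$ for every $t_0>0$. By (A2) and the continuity of the Dirichlet–Neumann operator, $b$ solves (1.1) on $(0,1]$. Assertions 1 and 2 follow from (a) and (c).

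Let $k\sim\lambda_n$ be given by (d). By (A1), $\Pi_k\eta_{n-1}(0)$ is negligible. By (a) and the choice of $A$, $\|\eta-\eta_n\|_{C^1}\le2\epsilon_{n+1}^{1/5}\le\lambda_n^{-3}$. Hence
$$
\|\Pi_k\eta(0)\|_{H^2}\gtrsim\epsilon_n^{-1/2}\to\infty ,
$$
and $\eta(0)\notin H^2$. Since $\eta(t)\to\eta(0)$ uniformly, weak compactness shows that $\|\nabla^2\eta(t)\|_{L^2}\to\infty$ as $t\to0$. Reversing time gives assertion 3. ∎

**Proof of Theorem 1.1.** Take $b_0=0$ above. Then $b_1$ equals the first perturbation $w$, up to a negligible error. By (5.8) and Bernstein's inequality,
$$
\lambda_1^{1-k}\|\nabla^k\eta_1\|_{L^\infty}+\lambda_1^{3/2-k}\|\nabla^k\psi_1\|_{L^\infty}\le\epsilon_1^{1/5}\qquad(0\le k\le3).
$$
The difference $b-b_1$ is $O(\lambda_1^{-3})$ in $C^1$ at all times, and in $H^s\subset C^3$ at $t=1$.

Reverse time and apply the scaling symmetry
$$
(\eta,\psi)\mapsto\big(\lambda_1\eta,\ \lambda_1^{3/2}\psi\big)\big(\lambda_1^{-1/2}t,\ \lambda_1^{-1}x\big).
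$$
For $\lambda_0$ large, this gives the required solution, with $\mathsf L=2\pi\lambda_1$ and $T=\lambda_1^{1/2}$. ∎
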